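\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}

\title[The Levine--Weinberger conjecture in the plane]{The Levine--Weinberger conjecture for arbitrary planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Neumann and Dirichlet eigenvalues of the Laplacian on any planar open set of finite area satisfy $\mu_{k+2}\leq\lambda_k$ for all $k\geq 1$. This is the two-dimensional case of the Levine--Weinberger conjecture, previously known for simply connected domains and for $k=1$. We apply Lorentz boosts to the Cauchy--Riemann operator and obtain a family of $(k+1)$-dimensional spaces of Neumann test functions, parametrized by the closed unit disk. If the inequality failed, the spectral projection of the Neumann Laplacian would turn this family into a nowhere vanishing function on the disk with winding number $-k$ along the boundary. The method gives the same inequality in every even dimension and, for odd $k$, in dimension three.
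\end{abstract}


\maketitle

\section{Introduction}

The purpose of this paper is to prove that, on a planar domain of any shape and any connectivity, at least $k+2$ Neumann eigenvalues of the Laplacian do not exceed the $k$th Dirichlet eigenvalue. To state the result, let $\Omega$ be a non-empty open subset of $\RR^d$, $d\geq 2$, of finite Lebesgue measure. No regularity of the boundary is assumed. The Dirichlet Laplacian on $\Omega$ has discrete spectrum
\[
0<\lambda_1\leq\lambda_2\leq\ldots,
\]
where each eigenvalue is repeated according to its multiplicity. The Neumann Laplacian is the self-adjoint operator in $L^2(\Omega)$ defined by the form $\int_\Omega|\nabla u|^2dx$ on $H^1(\Omega)$. We put
\begin{equation}\label{e:minmax}
\mu_j=\inf_{\substack{L\subset H^1(\Omega)\\ \dim L=j}}\ \max_{u\in L\setminus\{0\}}\frac{\int_\Omega|\nabla u|^2dx}{\int_\Omega|u|^2dx},\quad j\geq 1.
\end{equation}
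If the embedding $H^1(\Omega)\subset L^2(\Omega)$ is compact, for instance if $\Omega$ is a bounded Lipschitz domain, then $0=\mu_1\leq\mu_2\leq\ldots$ are the Neumann eigenvalues.

Levine and Weinberger \cite{LW} proved that
\begin{equation}\label{e:LW}
\mu_{k+d}\leq\lambda_k,\quad k\geq 1,
\end{equation}
for bounded convex domains. The assertion that \eqref{e:LW} holds without convexity is known as the Levine--Weinberger conjecture (see \cite{BLP,Roh23,TZ} for discussion). Our main result is its planar case.

\begin{thm}\label{t:plane}
Let $\Omega\subset\RR^2$ be a non-empty open set of finite area. Then
\begin{equation}\label{e:main}
\mu_{k+2}\leq\lambda_k
\end{equation}
for every $k\geq 1$.
\end{thm}

The shift $2$ cannot be replaced by $3$: for the unit disk, $\lambda_1\approx 5.78$ and $\mu_4\approx 9.33$. The proof of Theorem~\ref{t:plane} also gives a result in higher dimensions.

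\begin{thm}\label{t:higher}
Let $\Omega\subset\RR^d$ be a non-empty open set of finite measure. The inequality \eqref{e:main} holds in each of the following cases:
\begin{description}
\item[(i)] $d$ is even and $k\geq 1$ is arbitrary;
\item[(ii)] $d=3$ and $k$ is odd.
\end{description}
\end{thm}

For $d\geq 3$ this is weaker than \eqref{e:LW}, and we do not settle the conjecture in these dimensions. Nor do we prove that \eqref{e:main} is always strict.

The comparison of the two spectra goes back to P\'olya \cite{Polya}, who observed that $\mu_2<\lambda_1$ in the plane. Payne \cite{Payne} proved \eqref{e:main} for smooth convex planar domains in 1955. His result was extended to higher dimensions, under assumptions on the curvatures of the boundary, by Aviles \cite{Aviles} and Levine--Weinberger \cite{LW}. For general domains, Friedlander \cite{Fried} proved that $\mu_{k+1}\leq\lambda_k$, and Filonov \cite{Fil05} gave a short variational proof of the strict inequality. Rohleder \cite{Roh23} established \eqref{e:main} for bounded simply connected planar Lipschitz domains, and showed in \cite{Roh26} that it is strict for them. His proof uses the Hodge decomposition of vector fields, in which every hole produces a harmonic field and lowers the shift by one; see also Hua--M\"unch--Zhang \cite{HMZ}. For planar Lipschitz domains with holes, Tang and Zhang \cite{TZ} recently settled the case $k=1$. In higher dimensions, larger shifts are known for large $k$, with constants depending on the domain \cite{SF,FG}. When $d$ is large, they are also known for $k=1$ and for convex domains \cite{Fil26}.

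Two ingredients of our proof come from this literature. As in \cite{Fried,Fil05}, we add a plane wave to a space built from the first $k$ Dirichlet eigenfunctions. As in \cite{Roh23}, we pass from Dirichlet to Neumann test functions by means of a first order elliptic system. The new point is to use a whole family of such systems. The integrand $|\nabla u|^2-|u|^2$ is a Lorentzian form in $(u,-i\nabla u)$, so every Lorentz boost of the Cauchy--Riemann operator produces its own $(k+1)$-dimensional test space. When the velocity of the boost reaches the unit circle, this space becomes the one used in \cite{Fil05}, but its natural basis is twisted. The twist forces the existence of one more eigenvalue. The topological argument takes place in the disk of velocities, and therefore the topology of $\Omega$ plays no role.

Here is the plan of the paper. Section~\ref{s:boosts} introduces the boosted operators. In Section~\ref{s:test}, we construct the test functions and estimate their energy. In Section~\ref{s:projection}, we show that a failure of \eqref{e:main} would give a continuous family of invertible matrices on the closed unit ball, and we compute its boundary values. We rule out such a family for $d=2$ in Section~\ref{s:plane}, which proves Theorem~\ref{t:plane}. Theorem~\ref{t:higher} is proved in Section~\ref{s:higher}.

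\section{A family of first order operators}\label{s:boosts}

In this section, we attach to each point of the closed unit ball
\[
B=\{\xi\in\RR^d:|\xi|\leq 1\}
\]
some constant coefficient differential operators and a Fourier multiplier.

For $\xi\in B$, put
\[
s=s(\xi)=\sqrt{1-|\xi|^2},\qquad A_\xi=sI_d+\frac{\xi\xi^{\mathsf T}}{1+s}.
\]
The symmetric matrix $A_\xi$ depends continuously on $\xi\in B$. It fixes $\xi$ and acts as multiplication by $s$ on $\xi^\perp$. Consider the affine functions of $\eta\in\RR^d$ given by
\begin{equation}\label{e:symbols}
n_\xi(\eta)=1-\xi\cdot\eta\in\RR,\qquad p_\xi(\eta)=A_\xi(\eta-\xi)\in\RR^d.
\end{equation}
With $D=-i\nabla$, they define the operators
\[
N=n_\xi(D),\qquad P=(P_1,\ldots,P_d)=p_\xi(D),
\]
whose dependence on $\xi$ we omit from the notation. The operators $N,P_1,\ldots,P_d$ commute and are formally self-adjoint. They act on vector-valued functions componentwise, and we write $|Pu|^2=\sum_j|P_ju|^2$. The plane wave $e_\xi(x)=e^{i\xi\cdot x}$ satisfies
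\begin{equation}\label{e:Pe}
P_je_\xi=0,\quad j=1,\ldots,d.
\end{equation}

\begin{lem}\label{l:Lorentz}
For any $\xi\in B$ and $\eta\in\RR^d$, we have
\begin{equation}\label{e:Lorentz-symb}
|p_\xi(\eta)|^2-n_\xi(\eta)^2=s^2(|\eta|^2-1).
\end{equation}
For any function $u$ of class $H^1_{\rm loc}$ with values in $\CC^\ell$, we have almost everywhere
\begin{equation}\label{e:Lorentz}
|Pu|^2-|Nu|^2=s^2\left(|\nabla u|^2-|u|^2\right).
\end{equation}
\end{lem}

\begin{proof}
Write $\xi=t\omega$ with $t=|\xi|$ and $|\omega|=1$. Let $v_0\in\RR$ and $v=v_1\omega+v^\prime\in\RR^d$ with $v^\prime\perp\omega$. Then
\begin{align*}
|A_\xi(v-v_0\xi)|^2-|v_0-\xi\cdot v|^2&=(v_1-tv_0)^2+s^2|v^\prime|^2-(v_0-tv_1)^2\\
&=s^2\left(|v|^2-|v_0|^2\right).
\end{align*}
Taking $(v_0,v)=(1,\eta)$, we get \eqref{e:Lorentz-symb}. By separating real and imaginary parts, we see that the first and the last expressions also agree for $(v_0,v)\in\CC\times\CC^d$. Applying this to $(v_0,v)=(u,Du)$ for each component of $u$, we get \eqref{e:Lorentz}.
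\end{proof}

From now on, we fix an integer $\ell\geq 1$ and a real-linear map $\sigma(v)=\sum_{j=1}^dv_j\sigma_j$ from $\RR^d$ to the complex $\ell\times\ell$ matrices such that
\begin{equation}\label{e:Clifford}
\sigma(v)^*\sigma(v)=\sigma(v)\sigma(v)^*=|v|^2I_\ell,\quad v\in\RR^d.
\end{equation}
For $d=2$, we take
\begin{equation}\label{e:sigma2}
\ell=1,\qquad\sigma(v)=v_1+iv_2,
\end{equation}
and only this case is needed for Theorem~\ref{t:plane}. The choices for $d\geq 3$ are made in Section~\ref{s:higher}. We write $\sigma(P)=\sum_j\sigma_jP_j$, and denote by $\sigma(P)^*=\sum_j\sigma_j^*P_j$ its formal adjoint.

The function $p_\xi$ vanishes only at $\eta=\xi$ if $|\xi|<1$. If $|\xi|=1$, then $p_\xi(\eta)=-n_\xi(\eta)\xi$, which vanishes only on a hyperplane. So, for every $\xi\in B$, the matrix
\begin{equation}\label{e:M}
M_\xi(\eta)=n_\xi(\eta)\,\sigma(p_\xi(\eta))^{-1}
\end{equation}
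is defined for almost every $\eta$, and
\begin{equation}\label{e:M-boundary}
M_\xi(\eta)=-\sigma(\xi)^{-1},\quad|\xi|=1.
\end{equation}

\begin{lem}\label{l:M}
For every $\xi\in B$ and almost every $\eta\in\RR^d$, the operator norm of $M_\xi(\eta)$ satisfies
\begin{equation}\label{e:M-bound}
\|M_\xi(\eta)\|\leq 1+|\eta-\xi|^{-1}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{e:Clifford}, $\|M_\xi(\eta)\|=|n_\xi(\eta)|/|p_\xi(\eta)|$. This equals $1$ if $|\xi|=1$. If $|\xi|<1$, then $|p_\xi(\eta)|\geq s|\eta-\xi|$, and \eqref{e:Lorentz-symb} gives $n_\xi(\eta)^2\leq|p_\xi(\eta)|^2+s^2$. Hence $\|M_\xi(\eta)\|^2\leq 1+|\eta-\xi|^{-2}$.
\end{proof}

\section{Construction of test functions}\label{s:test}

We now show that the multipliers $M_\xi$ transform Dirichlet test functions into Neumann test functions. For $u\in H^1(\Omega,\CC^\ell)$, put
\[
Q(u)=\int_\Omega\left(|\nabla u|^2-|u|^2\right)dx.
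\]
We denote by $\langle\cdot,\cdot\rangle_\Omega$ and $\|\cdot\|_\Omega$ the $L^2$ inner product and norm on $\Omega$, and by $\|\cdot\|$ the $L^2$ norm on $\RR^d$. The Fourier transform is normalized to be unitary.

Let $f\in H^1_0(\Omega,\CC^\ell)$. Its extension by zero, still denoted by $f$, belongs to $H^1(\RR^d,\CC^\ell)$. It is also integrable, because $\Omega$ has finite measure, so $\hat f$ is bounded. We define a tempered distribution $R_\xi f$ on $\RR^d$ by
\begin{equation}\label{e:R}
\widehat{R_\xi f}(\eta)=M_\xi(\eta)\hat f(\eta).
\end{equation}
Since $d\geq 2$, the function $|\eta-\xi|^{-1}$ is locally integrable. Thus, by \eqref{e:M-bound}, the functions $M_\xi\hat f$ and $\eta_jM_\xi\hat f$ belong to $L^1+L^2$. It follows that $R_\xi f$ and its first derivatives belong to $L^\infty+L^2$. In particular, the restriction of $R_\xi f$ to $\Omega$ lies in $H^1(\Omega,\CC^\ell)$. For $d=2$, the operator $R_0$ is a constant multiple of the Cauchy transform.

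The following is the main estimate of the paper.

\begin{prop}\label{p:negative}
Let $\xi\in B$, $f\in H^1_0(\Omega,\CC^\ell)$ and $c\in\CC^\ell$. If $Q(f)<0$, then the function
\[
u=R_\xi f+c\,e_\xi
\]
satisfies $Q(u)<0$.
\end{prop}

\begin{proof}
First, assume that $|\xi|<1$. By \eqref{e:Lorentz}, the hypothesis $Q(f)<0$ means that
\begin{equation}\label{e:hyp}
\|Pf\|<\|Nf\|,
\end{equation}
and we have to show that $\|Pu\|_\Omega<\|Nu\|_\Omega$.

By \eqref{e:Pe} and \eqref{e:R}, the Fourier transform of $P_ju$ is $(p_\xi)_jM_\xi\hat f$. By \eqref{e:M}, this gives
\begin{equation}\label{e:system}
\sigma(P)u=Nf\quad\text{on }\RR^d.
\end{equation}
Moreover, $|p_\xi|^2|M_\xi\hat f|^2=n_\xi^2|\hat f|^2$ by \eqref{e:Clifford}. So Plancherel's theorem yields
\begin{equation}\label{e:upper}
\|Pu\|_\Omega\leq\|Pu\|=\|Nf\|.
\end{equation}

Next, for any $g\in H^1_0(\Omega,\CC^\ell)$, we have
\[
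\langle\sigma(P)u,Ng\rangle_\Omega=\langle Nu,\sigma(P)^*g\rangle_\Omega.
\]
Indeed, for $g\in C^\infty_c(\Omega,\CC^\ell)$, both sides equal $\langle u,N\sigma(P)^*g\rangle_\Omega$. Since $u\in H^1(\Omega,\CC^\ell)$, both sides are continuous in $g$ for the $H^1$ norm. We take $g=f$. By \eqref{e:Clifford} and Plancherel's theorem, $\|\sigma(P)^*f\|=\|Pf\|$. Using \eqref{e:system}, we get
\[
\|Nf\|^2=\langle Nu,\sigma(P)^*f\rangle_\Omega\leq\|Nu\|_\Omega\,\|Pf\|.
\]
In view of \eqref{e:hyp}, this implies
\begin{equation}\label{e:lower}
\|Nf\|<\|Nu\|_\Omega.
\end{equation}
The required inequality follows from \eqref{e:upper} and \eqref{e:lower}.

Now assume that $|\xi|=1$. Here we argue as in \cite{Fil05}. By \eqref{e:M-boundary}, we have $u=f_1+c\,e_\xi$, where $f_1=-\sigma(\xi)^{-1}f\in H^1_0(\Omega,\CC^\ell)$. The matrix $\sigma(\xi)$ is unitary, so $Q(f_1)=Q(f)$. We also have $Q(c\,e_\xi)=0$. The mixed terms in $Q(u)$ vanish after integration by parts, because $-\Delta e_\xi=e_\xi$. Hence $Q(u)=Q(f)<0$.
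\end{proof}

The operator $\sigma(P)$ ceases to be elliptic when $|\xi|=1$. Nevertheless, the test functions are weakly continuous up to the boundary of $B$.

\begin{prop}\label{p:continuity}
For any $f\in H^1_0(\Omega,\CC^\ell)$ and $g\in L^2(\Omega,\CC^\ell)$, the function $\xi\mapsto\langle R_\xi f,g\rangle_\Omega$ is continuous on $B$.
\end{prop}

\begin{proof}
The extension of $g$ by zero belongs to $L^1\cap L^2$. Therefore
\[
\langle R_\xi f,g\rangle_\Omega=\int_{\RR^d}\big\langle M_\xi(\eta)\hat f(\eta),\hat g(\eta)\big\rangle_{\CC^\ell}\,d\eta,
\]
and $|\hat f|\,|\hat g|\in L^1\cap L^\infty$. Let $\xi_m\to\xi$ in $B$. Then $M_{\xi_m}(\eta)\to M_\xi(\eta)$ whenever $p_\xi(\eta)\neq 0$, hence almost everywhere. Fix $\varepsilon\in(0,1)$ and consider only those $m$ for which $|\xi_m-\xi|<\varepsilon$. On the set $|\eta-\xi|\geq 2\varepsilon$, we have $\|M_{\xi_m}(\eta)\|\leq 1+\varepsilon^{-1}$ by \eqref{e:M-bound}, so the integrals over this set converge by dominated convergence. By \eqref{e:M-bound} again, the integrals over $|\eta-\xi|<2\varepsilon$, both for $\xi_m$ and for $\xi$, are bounded in absolute value by
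\[
\|\hat f\|_{L^\infty}\|\hat g\|_{L^\infty}\int_{|\zeta|<3\varepsilon}\left(1+|\zeta|^{-1}\right)d\zeta\leq C\varepsilon^{d-1},
\]
with $C$ independent of $m$ and $\varepsilon$. It remains to let $\varepsilon\to 0$.
\end{proof}

\section{Reduction to a family of matrices}\label{s:projection}

In this section and in the rest of the paper, we assume that \eqref{e:main} fails for some $k\geq 1$. A dilation of $\Omega$ multiplies all the numbers $\lambda_j$ and $\mu_j$ by a common factor. So we may assume that
\begin{equation}\label{e:failure}
\lambda_k<1<\mu_{k+2}.
\end{equation}

Let $\phi_1,\ldots,\phi_k$ be real orthonormal Dirichlet eigenfunctions with eigenvalues $\lambda_1,\ldots,\lambda_k$, and let $V$ be their complex span. By \eqref{e:failure},
\begin{equation}\label{e:V}
Q(f)<0,\quad f\in V\otimes\CC^\ell,\ f\neq 0.
\end{equation}
Let $\Pi$ be the spectral projection of the Neumann Laplacian associated with $[0,1]$, and let $E$ be its range. By \eqref{e:minmax} and \eqref{e:failure},
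\begin{equation}\label{e:dimE}
\dim E\leq k+1.
\end{equation}
The operator $\Pi$ commutes with complex conjugation. We apply it to vector-valued functions componentwise. If $\Pi u=0$, then the spectral measure of $u$ is carried by $(1,\infty)$. Hence, for $u\in H^1(\Omega,\CC^\ell)$,
\begin{equation}\label{e:injective}
u\neq 0,\ Q(u)\leq 0\quad\Longrightarrow\quad\Pi u\neq 0.
\end{equation}

For $\xi\in B$, define a linear map
\[
T_\xi:(V\otimes\CC^\ell)\oplus\CC^\ell\to E\otimes\CC^\ell,\qquad T_\xi(f,c)=\Pi\left((R_\xi f+c\,e_\xi)|_\Omega\right).
\]

\begin{prop}\label{p:T}
We have $\dim E=k+1$. The map $T_\xi$ is invertible for every $\xi\in B$ and depends continuously on $\xi$.
\end{prop}

\begin{proof}
Let $(f,c)\neq(0,0)$ and $u=(R_\xi f+c\,e_\xi)|_\Omega$. If $f\neq 0$, then $Q(u)<0$ by \eqref{e:V} and Proposition~\ref{p:negative}; in particular, $u\neq 0$. If $f=0$, then $u=c\,e_\xi\neq 0$ and $Q(u)=(|\xi|^2-1)|c|^2|\Omega|\leq 0$. In both cases $\Pi u\neq 0$ by \eqref{e:injective}. Thus $T_\xi$ is injective. By \eqref{e:dimE}, $\dim E=k+1$ and $T_\xi$ is bijective. Since $E$ is finite-dimensional, continuity follows from Proposition~\ref{p:continuity} and from the continuity of $\xi\mapsto e_\xi\in L^2(\Omega)$.
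\end{proof}

By \eqref{e:V} and \eqref{e:injective}, the real functions $\Pi\phi_1,\ldots,\Pi\phi_k$ are linearly independent. We complete them to a basis of $E$ by a real function $\psi$. Using this basis of $E$ and the basis $\phi_1,\ldots,\phi_k$ of $V$, we regard $T_\xi$ as a matrix acting on $\CC^{k+1}\otimes\CC^\ell$. Write
\[
\Pi e_\xi=\sum_{j=1}^kb_j(\xi)\,\Pi\phi_j+\delta(\xi)\,\psi.
\]
The column $b=(b_1,\ldots,b_k)^{\mathsf T}$ and the function $\delta$ are continuous. Since $e_{-\xi}=\overline{e_\xi}$ and the basis is real,
\begin{equation}\label{e:real}
b(-\xi)=\overline{b(\xi)},\qquad\delta(-\xi)=\overline{\delta(\xi)}.
\end{equation}
By \eqref{e:M-boundary}, the boundary values of the family are
\begin{equation}\label{e:T-boundary}
T_\xi=\begin{pmatrix}-I_k\otimes\sigma(\xi)^{-1}&b(\xi)\otimes I_\ell\\ 0&\delta(\xi)I_\ell\end{pmatrix},\quad|\xi|=1.
\end{equation}
In particular, $\delta$ has no zeros on the unit sphere.

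\section{The planar case}\label{s:plane}

We can now prove Theorem~\ref{t:plane}. Let $d=2$, and let $\sigma$ be given by \eqref{e:sigma2}. By Proposition~\ref{p:T}, the function $\xi\mapsto\det T_\xi$ is continuous and has no zeros on the closed disk $B$. Hence its restriction to the unit circle has winding number $0$.

On the other hand, \eqref{e:T-boundary} gives
\[
\det T_\xi=(-1)^k(\xi_1+i\xi_2)^{-k}\,\delta(\xi),\quad|\xi|=1.
\]
Let $m$ be the winding number of $\delta$ along the unit circle. The map $\xi\mapsto-\xi$ is a rotation, so $\delta(-\xi)$ has winding number $m$, whereas $\overline{\delta(\xi)}$ has winding number $-m$. By \eqref{e:real}, $m=0$. Thus the winding number of $\det T_\xi$ equals $-k\neq 0$. This contradiction shows that \eqref{e:failure} is impossible, and Theorem~\ref{t:plane} is proved.

\section{Higher dimensions}\label{s:higher}

This section contains the proof of Theorem~\ref{t:higher} for $d\geq 3$. The winding number is replaced by homotopy classes in the stable group $\GL=\bigcup_m\GL(m,\CC)$. Recall that the class of a block diagonal map is the sum of the classes of its blocks, that pointwise inversion changes the sign of a class, and that multiplication by a constant invertible matrix does not change it.

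We use the following form of Bott periodicity, due to Atiyah, Bott and Shapiro \cite{ABS}. Let $d$ be even, $\ell=2^{d/2-1}$, and let $\sigma(v)$ be the matrix, in orthonormal bases, of Clifford multiplication by $v\in\RR^d$ from positive to negative half-spinors. Then \eqref{e:Clifford} holds, and the class $[\sigma]$ of the restriction of $\sigma$ to $S^{d-1}$ generates $\pi_{d-1}(\GL)\cong\ZZ$. This is our choice of $\sigma$ for even $d$. For $d=3$, we take $\ell=2$ and let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. Then \eqref{e:Clifford} holds, and
\begin{equation}\label{e:Pauli}
\sigma(v)^*=\sigma(v),\qquad\sigma_2\,\overline{\sigma(v)}\,\sigma_2^{-1}=-\sigma(v).
\end{equation}

First, we remove $b$ and $\delta$ from the boundary values \eqref{e:T-boundary}.

\begin{lem}\label{l:G}
There is a continuous map $G:B\to\GL((k+1)\ell,\CC)$ such that
\begin{equation}\label{e:G-boundary}
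G(\xi)=\begin{pmatrix}-I_k\otimes\sigma(\xi)^{-1}&0\\ 0&I_\ell\end{pmatrix},\quad|\xi|=1.
\end{equation}
If $d=3$, it can be chosen so that, with $J=I_{k+1}\otimes\sigma_2$,
\begin{equation}\label{e:G-symmetry}
G(-\xi)=J\,\overline{G(\xi)}\,J^{-1},\quad\xi\in B.
\end{equation}
\end{lem}

\begin{proof}
The sphere $S^{d-1}$ is simply connected, so $\delta=e^h$ on $S^{d-1}$ with a continuous function $h$. By \eqref{e:real}, $h(-\omega)-\overline{h(\omega)}=2\pi im$ for some integer $m$ independent of $\omega$. Replacing $\psi$ by $(-1)^m\psi$ and $h$ by $h-\pi im$, we may assume that $m=0$. For $0\leq t\leq 1$ and $|\omega|=1$, put
\[
K(t\omega)=\begin{pmatrix}I_k&t\,b(\omega)\\ 0&e^{th(\omega)}\end{pmatrix}.
\]
Then $K:B\to\GL(k+1,\CC)$ is continuous and $K(-\xi)=\overline{K(\xi)}$. By Proposition~\ref{p:T} and \eqref{e:T-boundary}, the map $G(\xi)=(K(\xi)^{-1}\otimes I_\ell)\,T_\xi$ is continuous, invertible and satisfies \eqref{e:G-boundary}.

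Let $d=3$. By \eqref{e:symbols}, $n_\xi(-\eta)=n_{-\xi}(\eta)$ and $p_\xi(-\eta)=-p_{-\xi}(\eta)$. Together with \eqref{e:Pauli}, this gives
\[
\sigma_2\,\overline{M_\xi(-\eta)}\,\sigma_2^{-1}=M_{-\xi}(\eta),
\]
that is, $\sigma_2\overline{R_\xi f}=R_{-\xi}(\sigma_2\bar f)$. We also have $\sigma_2\overline{c\,e_\xi}=(\sigma_2\bar c)\,e_{-\xi}$. Since $\Pi$ commutes with conjugation and our bases are real, it follows that $J\,\overline{T_\xi}=T_{-\xi}J$. The matrix $J$ commutes with $K(\xi)\otimes I_2$, and we obtain \eqref{e:G-symmetry}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:higher}]
Let $d\geq 4$ be even. The map \eqref{e:G-boundary} has class $-k[\sigma]\neq 0$ in $\pi_{d-1}(\GL)$. So it has no continuous invertible extension to $B$, which contradicts Lemma~\ref{l:G}. Together with Theorem~\ref{t:plane}, this proves (i).

Let $d=3$. We will show that \eqref{e:failure} forces $k$ to be even. Denote by $\mathcal G$ the set of continuous maps $B\to\GL(2k+2,\CC)$ with the boundary values \eqref{e:G-boundary}. For $G_1,G_2\in\mathcal G$, let $w(G_1,G_2)\in\pi_3(\GL)\cong\ZZ$ be the class of the map on
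\[
S^3=\{(\xi,t)\in\RR^3\times\RR:|\xi|^2+t^2=1\}
\]
which equals $G_1(\xi)$ for $t\geq 0$ and $G_2(\xi)$ for $t\leq 0$. This difference class is antisymmetric and satisfies
\begin{equation}\label{e:additive}
w(G_1,G_3)=w(G_1,G_2)+w(G_2,G_3).
\end{equation}
By \eqref{e:Pauli}, the formula $(\Theta G_1)(\xi)=J\,\overline{G_1(-\xi)}\,J^{-1}$ defines a map $\Theta:\mathcal G\to\mathcal G$. The map $(\xi,t)\mapsto(-\xi,t)$ of $S^3$ has degree $-1$. Complex conjugation acts trivially on $\pi_3(\GL)$, because this group is generated by the inclusion of $\operatorname{SU}(2)$, on which complex conjugation is an inner automorphism. Hence
\begin{equation}\label{e:Theta}
w(\Theta G_1,\Theta G_2)=-w(G_1,G_2).
\end{equation}

Consider the unitary matrices
\[
G_\pm(\xi)=\begin{pmatrix}I_k\otimes\big(-\sigma(\xi)\pm is(\xi)I_2\big)&0\\ 0&I_2\end{pmatrix},\quad\xi\in B.
\]
Since $\sigma(\xi)^{-1}=\sigma(\xi)$ for $|\xi|=1$, we have $G_\pm\in\mathcal G$. By \eqref{e:Pauli}, $\Theta G_+=G_-$. Moreover,
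\[
-\sigma(\xi)+itI_2=i\big(tI_2+i\sigma(\xi)\big),
\]
and $(\xi,t)\mapsto tI_2+i\sigma(\xi)$ is a homeomorphism of $S^3$ onto $\operatorname{SU}(2)$. So $w(G_+,G_-)=\pm k$.

The map $G$ of Lemma~\ref{l:G} satisfies $\Theta G=G$. By \eqref{e:Theta}, $w(G,G_-)=-w(G,G_+)=w(G_+,G)$. By \eqref{e:additive}, we conclude that
\[
\pm k=w(G_+,G)+w(G,G_-)=2\,w(G_+,G).
\]
Thus $k$ is even, which proves (ii).
\end{proof}

\end{document}
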